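\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\operatorname{\mathbf E}}
\newcommand{\Var}{\operatorname{\mathbf{Var}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ranking}{\textsf{Ranking}}

\title{Online Rounding of Bipartite Matchings via \Ranking:\\ A $3/4$ Ratio, and the Optimal Rate for Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{titlepage}
\thispagestyle{empty}
\maketitle

\begin{abstract}
We study the online rounding problem, in which a fractional bipartite matching is revealed one vertex at a time and must be turned into an integral matching as it arrives.
An algorithm has rounding ratio $c$ if it matches every edge with probability at least $c$ times the value of the edge.
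Naor et al.\ (SODA 2025) obtained the ratio $0.652$ and showed that no ratio above $0.829$ is possible.
To our knowledge, later improvements stop at about $0.68$.

In this paper, we round with a weighted \Ranking\ algorithm whose weights are Lagrange multipliers.
We show that it achieves the ratio $3/4$.
If all edge values are at most $\eps$, it achieves the ratio $1-1.1\sqrt{\eps}$, which is optimal up to the constant $1.1$.
In particular, the optimal competitive ratio for online matching on $d$-regular bipartite graphs is $1-\Theta(1/\sqrt d)$.
This closes the gap left by Cohen and Wajc (SODA 2018).
\end{abstract}
\end{titlepage}

\section{Introduction}

Many algorithms for online matching and online edge coloring first compute a fractional solution and then round it.
The cost of the second step is captured by the following problem, formulated by Naor et al.~\cite{NSW} under the name of online dependent rounding.

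\paragraph{Online Rounding.}
The adversary fixes a finite bipartite graph $(L\cup R,E)$, an arrival order of $R$, and a fractional matching $x$.
That is, every edge has a value $x_{uv}>0$, and the values at each vertex sum to at most $1$.
When $v\in R$ arrives, its edges and their values are revealed.
The algorithm must then irrevocably match $v$ to an unmatched neighbor or leave it unmatched.
The algorithm has \emph{rounding ratio} $c$ if, on every input, each edge $(u,v)$ is matched with probability at least $c\cdot x_{uv}$.

\medskip

Offline, the ratio $1$ is possible because the bipartite matching polytope is integral.
Online, all neighbors of an arriving vertex may happen to be matched already.
One can keep the offline vertices independent, by letting them propose independently and discarding every vertex that has proposed.
This gives the ratio $1-1/e$.
To do better, an algorithm has to control the correlations among the offline vertices.

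\paragraph{Prior Works.}
Naor et al.~\cite{NSW} obtained the ratio $0.652$, and proved that no algorithm exceeds $2\sqrt2-2\approx0.828$.
Braverman et al.~\cite{BDPSW} obtained $0.678$ for a closely related Bayesian problem.
A rounding ratio of about $0.68$ has also been reported by Harris et al.~\cite{HLRV}.
These results rely on sampling schemes with negative correlation.
Buchbinder et al.~\cite{BNW} studied special fractional matchings that can be rounded without loss.
Online correlated selection~\cite{FHTZ,GHHNYZ} is a related form of rounding, with guarantees for vertices rather than for individual edges.

The loss vanishes when all values are small.
The basic example is a $d$-regular graph with $x_{uv}=1/d$.
For such graphs, Cohen and Wajc~\cite{CW} gave an online matching algorithm with competitive ratio $1-O(\sqrt{\log d}/\sqrt d)$.
They also proved that every randomized algorithm has competitive ratio $1-\Omega(1/\sqrt d)$.
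For values at most $\eps$, the per-edge guarantee that we know of is $1-\tilde O(\eps^{1/3})$~\cite{CW,CPW}.
Blikstad et al.~\cite{BSVW} showed that the loss vanishes even under edge arrivals.

\subsection{Our Results}

Our starting point is the weighted \Ranking\ algorithm of Tang, Wu and Zhang~\cite{TWZ} for oblivious matching, which builds on~\cite{KVV,AGKM,DJK}.
There, a random rank at each vertex of one side perturbs the weights, and edges are chosen greedily.
The analysis shares the gain of each matched edge, fixes all ranks but one, and argues through a marginal rank and monotonicity.
We apply this idea to online rounding, where the input has no weights at all.

\begin{theorem}\label{thm:main}
There is an online rounding algorithm that matches every edge $(u,v)$ with probability exactly $\frac34x_{uv}$.
For every $\eps>0$, the ratio $\frac34-\eps$ can be achieved in time polynomial in $1/\eps$ and a given bound $n$ on the number of vertices.
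\end{theorem}

Running time counts real arithmetic operations, exponentials, logarithms and uniform samples.

\begin{theorem}\label{thm:small}
For every $\eps\in(0,1]$, there is an online rounding algorithm with ratio $1-1.1\sqrt\eps$ on inputs in which all values are at most $\eps$.
\end{theorem}

On a $d$-regular graph, Theorem~\ref{thm:small} with $x_{uv}=1/d$ matches every vertex with probability at least $1-1.1/\sqrt d$.
Together with the hardness result of~\cite{CW} stated above, this determines the optimal rate.
It also shows that the order $\sqrt\eps$ in Theorem~\ref{thm:small} cannot be improved.

\begin{corollary}
The optimal competitive ratio of randomized algorithms for online matching on $d$-regular bipartite graphs is $1-\Theta(1/\sqrt d)$.
\end{corollary}

We change the method of~\cite{TWZ} in two ways.
First, the weights and the perturbations are Lagrange multipliers, chosen anew at each arrival.
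Second, the gain of the online vertex is passed on to all of its neighbors in proportion to their values, in the spirit of the auctions for dissolving a partnership~\cite{CGK}.
Each offline vertex can then secure the gain it would have if its marginal rank grew by an \emph{independent} exponential amount.
What remains is a question about a single vertex, and no negative correlation has to be proved.

We remark that the optimal ratio for arbitrary values is not determined here: it lies between $3/4$ and $2\sqrt2-2$.
We make no claim on running time in Theorem~\ref{thm:small}.

\section{\Ranking\ on Fractional Bipartite Matchings}\label{sec:ranking}

A \emph{bid function} is a continuous non-increasing function $b:[0,1]\to[0,\infty)$ with $b(1)=0$.
A \emph{profile} for $v\in R$ consists of a bid function $b_u$ for each neighbor $u$ of $v$.

\paragraph{Weighted \Ranking\ Algorithm.}
The vertices $u\in L$ have independent uniform ranks $y_u\in[0,1]$, which are kept for the whole run.
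When $v$ arrives, draw a profile with fresh randomness from a distribution $\mathcal D_v$.
Among the unmatched neighbors with a positive bid $b_u(y_u)$, if there are any, match $v$ to the highest bidder.
Ties are broken by a fixed order.

\medskip

The distribution $\mathcal D_v$ depends on the input revealed so far, but not on the ranks or on earlier draws.
Our task is to show that suitable distributions exist.
Throughout this section we fix an arrival $v$ and the distributions used before it.
We write $I_u$ for the indicator that $u$ is matched to $v$.

We begin with two standard properties of \Ranking.
Fix $u$, the drawn profiles, and the ranks of all vertices other than $u$.
Let $B$ be the winning bid at $v$ in the run from which $u$ is removed, with $B=0$ if $v$ is unmatched in that run.

\begin{lemma}[Monotonicity]\label{lem:mono}
For every $y_u$, the winning bid at $v$ in the actual run is at least $B$.
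\end{lemma}
\begin{proof}
It suffices to show that, at all times, an offline vertex that is unmatched in the run without $u$ is also unmatched in the actual run.
Suppose this holds before some arrival, and the actual run gives that arrival to $u'\neq u$.
If $u'$ is still unmatched in the run without $u$, then it is also the highest bidder among the smaller set of candidates there.
Hence it is matched in both runs, and the claim follows by induction.
\end{proof}

\begin{lemma}[Marginal Ranks]\label{lem:marginal}
There are \emph{marginal ranks} $0\le\theta_u\le\theta'_u\le1$, not depending on $y_u$, with the following properties, up to endpoints.
The vertex $u$ is matched before $v$ arrives if and only if $y_u<\theta_u$.
It is matched to $v$ if and only if $\theta_u<y_u<\theta'_u$.
Moreover, $B\ge b_u(\theta'_u)$.
\end{lemma}
\begin{proof}
As long as $u$ is unmatched, the actual run agrees with the run without $u$.
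Thus $u$ is matched by a given time exactly when, at some arrival up to that time, its bid is positive and beats the winning bid of the run without $u$.
Each of these conditions holds on an initial interval of ranks, and so does their union.
Let $\theta_u$ and $\theta'_u$ be the lengths of this union before and after $v$.
For $y_u>\theta'_u$, the vertex $u$ is available but does not win $v$, so $b_u(y_u)\le B$.
The last claim follows from continuity, or from $b_u(1)=0$ if $\theta'_u=1$.
\end{proof}

We now regard the marginal ranks as random variables.
By Lemma~\ref{lem:marginal}, every Lipschitz function $\Psi$ satisfies
\begin{equation}\label{eq:increment}
\E[\Psi(\theta'_u)]-\E[\Psi(\theta_u)]=\E[\Psi'(y_u)\cdot I_u].
\end{equation}
In particular, the edge $(u,v)$ is matched with probability $\E[\theta'_u]-\E[\theta_u]$.

\paragraph{Ideal Ranks.}
Give each neighbor $u$ of $v$ a \emph{share} $\gamma_u>0$, where $\sum_u\gamma_u\le1$.
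Fix numbers $C_u$ and $Z_u$ such that $\theta_u\le C_u\le Z_u\le1$ always holds and $Z_u<C_u+1$.
For $C\ge0$, define the increasing concave function
\[
\varphi_C(t)=\begin{cases}t,&t\le C,\\ C+1-e^{C-t},&t>C.\end{cases}
\]
Throughout the paper, $X$ is an exponential random variable of mean $1$, independent of everything else.
The \emph{ideal rank} of $u$ is
\[
Y_u=\varphi_{C_u}(\theta_u+\gamma_uX).
\]
Its distribution has no atoms.
We will show that the algorithm can do as well as if $u$ were offered $v$ with probability $\gamma_u$, had rank $Y_u$ in that event, and could accept whenever $Y_u<Z_u$.

\paragraph{Perturbed Weights and Bids.}
Suppose that each neighbor $u$ has a weight $w_u\in\mathbb R$ and a bounded non-decreasing function $F_u$.
Its \emph{perturbed weight} at rank $y$ is
\[
h_u(y)=(w_u-F_u(y))^+\cdot\one[y<Z_u].
\]
Its bid is zero for $y>Z_u$, and for $y\le Z_u$ it is
\begin{equation}\label{eq:bid}
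b_u(y)=\E\Big[h_u\Big(\varphi_{C_u}\big(\varphi_{C_u}^{-1}(y)+\gamma_uX\big)\Big)\Big].
\end{equation}
This function is Lipschitz and non-increasing, with $0\le b_u\le h_u$ and $b_u(Z_u)=0$.
Hence it is a bid function, and it ensures $\theta'_u\le Z_u$.
Write~\eqref{eq:bid} as $\gamma_u^{-1}\int_t^\infty h_u(\varphi_{C_u}(s))e^{(t-s)/\gamma_u}\,ds$ with $t=\varphi_{C_u}^{-1}(y)$.
Differentiating gives, for almost every $y<Z_u$,
\begin{equation}\label{eq:ode}
h_u(y)-b_u(y)=-\gamma_u\cdot\min\{1,\,1-y+C_u\}\cdot b_u'(y).
\end{equation}
Neighbors with large marginal ranks need not be treated separately: the same bid function serves every value of $\theta_u$.

\paragraph{Gain Sharing.}
Suppose that $v$ is matched to $u^*$ with bid $b^*$.
Every neighbor $u$ of $v$, matched or not, receives $\gamma_ub^*$.
In addition, $u^*$ receives $h_{u^*}(y_{u^*})-b^*$.
Let $\alpha_u$ be the total received by $u$, with $\alpha_u=0$ if $v$ is unmatched.
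Since the shares sum to at most $1$,
\begin{equation}\label{eq:budget}
\sum_u\alpha_u\le\sum_uh_u(y_u)\cdot I_u.
\end{equation}

The next lemma is the core of the analysis.

\begin{lemma}[Gain of a Neighbor]\label{lem:gain}
Under the bids~\eqref{eq:bid}, we have $\E[\alpha_u]\ge\gamma_u\E[h_u(Y_u)]$ for every neighbor $u$.
\end{lemma}
\begin{proof}
Fix the earlier profiles and all ranks except $y_u$, and drop the subscript $u$.
If $y\in(\theta,\theta')$, then $u$ wins and $\alpha=h(y)-(1-\gamma)b(y)$.
Otherwise $\alpha\ge\gamma B\ge\gamma b(\theta')$ by Lemmas~\ref{lem:mono} and~\ref{lem:marginal}.
So the expectation of $\alpha$ over $y$ is at least $H(\theta')$, where
\[
H(t)=\gamma(1-t+\theta)\,b(t)+\int_\theta^t\big(h(y)-(1-\gamma)b(y)\big)\,dy.
\]
By~\eqref{eq:ode}, for almost every $t\in(\theta,Z)$,
\[
H'(t)=\gamma(1-t+\theta)b'(t)+h(t)-b(t)
=\gamma\, b'(t)\cdot\big(1-t+\theta-\min\{1,1-t+C\}\big).
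\]
We have $b'(t)\le0$, and the last factor is non-positive because $\theta\le t$ and $\theta\le C$.
Hence
\[
H(\theta')\ge H(\theta)=\gamma\, b(\theta)=\gamma\E[h(Y)\mid\theta].
\]
Taking the expectation over the variables that we fixed proves the lemma.
\end{proof}

The lemma holds for every choice of weights.
By convex duality, we can therefore prescribe the matching probabilities and also bound the ranks at which the matches occur.

\begin{lemma}[Simulation]\label{lem:simulation}
For each neighbor $u$, let $0<p_u<\gamma_u\Pr[Y_u<Z_u]$, and choose $z_u<Z_u$ such that $\gamma_u\Pr[Y_u<z_u]=p_u$.
Suppose that finitely many bounded non-decreasing functions $f_{uk}$ and numbers $q_{uk}$ satisfy
\[
\gamma_u\E\big[f_{uk}(Y_u)\cdot\one[Y_u<z_u]\big]<q_{uk}.
\]
Then there is a distribution $\mathcal D_v$, supported on finitely many profiles of the form~\eqref{eq:bid}, under which $\E[I_u]=p_u$ and $\E[f_{uk}(y_u)I_u]\le q_{uk}$ for all $u$ and $k$.
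\end{lemma}
\begin{proof}
Take any multipliers $w_u\in\mathbb R$ and $\lambda_{uk}\ge0$, and use the profile~\eqref{eq:bid} with $F_u=\sum_k\lambda_{uk}f_{uk}$.
A winner has a positive bid, and hence $h_u(y_u)=w_u-F_u(y_u)$.
By~\eqref{eq:budget} and Lemma~\ref{lem:gain}, for all thresholds $z'_u\le Z_u$,
\begin{equation}\label{eq:dual}
\sum_u\E\big[(w_u-F_u(y_u))I_u\big]\ge\sum_u\gamma_u\E[h_u(Y_u)]
\ge\sum_u\gamma_u\E\big[(w_u-F_u(Y_u))\one[Y_u<z'_u]\big].
\end{equation}
Let $K$ be the set of vectors $(p',q')$ for which the conclusion of the lemma can be achieved.
This set is convex, and it is closed under increasing $q'$.

Let $(p',q')$ be sufficiently close to $(p,q)$.
Since $Y_u$ has no atoms and the inequalities are strict, $(p',q')$ also satisfies the hypotheses, with some thresholds $z'_u$.
Suppose it lies outside the closure of $K$.
Then some linear function $\sum_u w_uP_u-\sum_{u,k}\lambda_{uk}Q_{uk}$ of $(P,Q)$ is larger at $(p',q')$ than its supremum over $K$.
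This supremum is finite, so $\lambda_{uk}\ge0$.
This contradicts~\eqref{eq:dual}.

Thus $(p,q)$ is an interior point of the closure of $K$.
A convex set in finite dimension has the same interior as its closure, so $(p,q)\in K$.
\end{proof}

\section{\Ranking\ with Arbitrary Edge Values}

In this section we prove Theorem~\ref{thm:main}.
The \emph{load} of $u\in L$ is the sum of the values of its edges revealed so far.
Let
\[
m(a)=\tfrac34a,\qquad C(a)=\min\{1.4a,\ 0.1+0.9a\},\qquad V(a)=\frac{a(1+a)}{21}.
\]
We maintain the following invariant for every offline vertex, where $a$ is its load and $\theta$ is its marginal rank:
\begin{equation}\label{eq:invariant}
0\le\theta\le C(a),\qquad \E[\theta]=m(a),\qquad \Var[\theta]\le V(a).
\end{equation}
Initially $a=\theta=0$, and the invariant holds.

Consider a new edge of value $x\in(0,1-a]$ at this vertex.
We use the parameters $\gamma=x$, $C=C(a)$ and $Z=C(a+x)$.
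The only exception is $(a,x)=(0,1)$, where we take $Z=0.8$ so that $Z<C+1$.
The next two lemmas hold for any random variable $\theta$ satisfying~\eqref{eq:invariant}, with $Y=\varphi_C(\theta+xX)$.
The first says that the ideal rank is small often enough.

\begin{lemma}[Availability]\label{lem:available}
We have $\Pr[Y\ge Z]\le e^{-1.388}<0.2496$.
\end{lemma}
\begin{proof}
Let $\delta=Z-C$. Since $\varphi_C^{-1}(Z)=C-\ln(1-\delta)$,
\begin{equation}\label{eq:waste}
\Pr[Y\ge Z]=\E\big[e^{-(C-\theta)/x}\big]\cdot(1-\delta)^{1/x}.
\end{equation}
If $x=1$, this equals $0.2$.
If $a+x\le0.2$, then $\delta=1.4x$ and it is at most $e^{-1.4}$.
In all other cases $\delta=S+0.9x$, where $S=0.1+0.9a-C(a)=(0.1-0.5a)^+$.
Define
\[
G=0.1+0.9a-\theta\ge0,\qquad \Gamma(t)=-t\ln\E\big[e^{-G/t}\big].
\]
By~\eqref{eq:waste}, we need $\Gamma(x)\ge1.388x+S+\ln(1-S-0.9x)$.
We have $\ln r\le\mu r-1-\ln\mu$ for all $r,\mu>0$.
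So it suffices to show, for some $\mu>0$, that
\begin{equation}\label{eq:tangent}
\Gamma(x)\ge(1.388-0.9\mu)x+(\mu-1-\ln\mu)-(\mu-1)S.
\end{equation}

We first bound $\Gamma$ at two points, using quadratic majorants as in the proof of Bennett's inequality.
The invariant gives
\[
\E[G]=M_1:=0.1+0.15a,\qquad \E[G^2]\le M_2:=M_1^2+V(a).
\]
The third derivative of $e^{-s}$ is negative.
Hence the quadratic that agrees with $e^{-s}$ at $0$ and is tangent to it at $s_0>0$ lies above it on $[0,\infty)$.
Taking $s_0=1,2,4$ and rounding upwards gives the majorants
\[
1-0.8963s+0.2643s^2,\qquad 1-0.729s+0.149s^2,\qquad 1-0.4725s+0.0568s^2.
\]
They give the following bounds.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llcccc}
\hline
Quantity & Upper bound & $a=0$ & $a=0.2$ & $a=0.5$ & $a=1$\\
\hline
$\E[e^{-3G}]$ & $1-2.6889M_1+2.3787M_2$ & $0.7549$ & $0.7179$ & & $0.7030$\\
$\E[e^{-7G}]$ & $1-5.103M_1+7.301M_2$ & $0.5628$ & & $0.5914$ & \\
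$\E[e^{-7G}]$ & $1-3.3075M_1+2.7832M_2$ & & & $0.6059$ & $0.6122$\\
\hline
\end{tabular}
\end{center}
Each upper bound is convex in $a$, and $S$ is linear on $[0,0.2]$ and on $[0.2,1]$.
Therefore, for all $a\in[0,1]$,
\[
\E[e^{-7G}]\le0.6122<e^{-0.49},\qquad \E[e^{-3G}]\le0.718(1+0.9S)<e^{-0.33+0.9S}.
\]
That is, $\Gamma(1/7)\ge0.07$ and $\Gamma(1/3)\ge0.11-0.3S$.

The function $\Gamma$ is non-decreasing by Jensen's inequality.
It is concave, because $-\Gamma$ is the perspective of the convex function $s\mapsto\ln\E[e^{-sG}]$.
We verify~\eqref{eq:tangent} in three ranges.
\begin{itemize}
\item For $x\le1/7$, take $\mu=1$. The right side is $0.488x$. We have $\Gamma(x)\ge0.49x$, since $e^{-G/x}\le e^{-7G}$.
\item For $1/7\le x\le1/3$, take $\mu=1.31$. The right side is at most $0.209x+0.04-0.31S$. This linear function lies below $\Gamma$ at both endpoints, and hence between them.
\item For $x\ge1/3$, take $\mu=1.55$. The right side is at most $0.112-0.007x-0.55S$, which is at most $0.11-0.3S\le\Gamma(1/3)\le\Gamma(x)$.\qedhere
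\end{itemize}
\end{proof}

The second lemma controls the growth of the variance.
The increase of $\E[\theta^2]$ that the invariant allows is
\begin{equation}\label{eq:q}
q(a,x):=m(a+x)^2-m(a)^2+V(a+x)-V(a)=x\Big(\frac32m(a)+\frac{9x}{16}+\frac{1+2a+x}{21}\Big).
\end{equation}

\begin{lemma}[Second Moment]\label{lem:variance}
For every $z$, we have $\frac32z-2\E[(z-Y)^+]\le q(a,x)/x-0.0008$.
In particular, if $\Pr[Y<z]=3/4$, then $x\E\big[2Y\cdot\one[Y<z]\big]<q(a,x)$.
\end{lemma}
\begin{proof}
Let $g=C(a)-m(a)=\min\{0.65a,\ 0.1+0.15a\}$.
The function $(z-\varphi_C(\theta+xX))^+$ is convex in $\theta$.
So replacing $\theta$ by its mean does not increase $\E[(z-Y)^+]$.
This replacement turns $Y$ into $Y_0=m(a)+\varphi_g(xX)$.
Moreover $(z-Y_0)^+\ge(z-Y_0)\one[X<\ln4]$, and $\Pr[X<\ln4]=3/4$.
Hence
\[
\tfrac32z-2\E[(z-Y)^+]\le\tfrac32m(a)+\tfrac{9}{16}x+D(x,g),
\quad\text{where}\quad
D(x,g)=2\int_0^{\ln4}\varphi_g(xs)e^{-s}\,ds-\tfrac{9}{16}x.
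\]
It remains to prove that $D(x,g)\le(1+2a+x)/21-0.0008$.

The difference $t-\varphi_g(t)$ is a convex function of $t-g$.
Thus $D$ is jointly concave in $(x,g)$, and it lies below each of its tangent planes.
For $g\le x\ln4$, integration gives
\[
D(x,g)=\frac{23x}{16}-\frac{1+g}{2}+\frac{\frac12e^g4^{-x}-2x^2e^{-g/x}}{1+x}.
\]
At $(x,g)=(0.5,0.13)$ we get $D=0.08653\ldots$, $\partial_xD=0.05746\ldots$ and $\partial_gD=0.20383\ldots$.
Consequently, for all $x,g\ge0$,
\[
D(x,g)\le0.0314+0.0575x+0.204g.
\]
Since $0.0575>1/21$ and $x\le1-a$,
\[
D(x,g)-\frac{1+2a+x}{21}\le0.0889-0.0575a+0.204g-\frac{2+a}{21}.
\]
The right side is linear in $a$ on $[0,0.2]$ and on $[0.2,1]$.
Its values at $a=0,\,0.2,\,1$ are below $-0.006$, $-0.0008$ and $-0.06$, respectively.
This proves the first claim.
The second follows because $\E[Y\cdot\one[Y<z]]=\frac34z-\E[(z-Y)^+]$ when $\Pr[Y<z]=3/4$.
\end{proof}

We can now prove the first part of Theorem~\ref{thm:main}.
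Suppose that~\eqref{eq:invariant} holds when $v$ arrives, and let $a_u$ be the load of the neighbor $u$.
Apply Lemma~\ref{lem:simulation} with
\[
p_u=\tfrac34x_{uv},\qquad f_u(y)=2\min\{y,1\},\qquad q_u=q(a_u,x_{uv}).
\]
Its hypotheses hold by Lemmas~\ref{lem:available} and~\ref{lem:variance}.
The resulting distribution $\mathcal D_v$ depends only on the input so far, and it matches $(u,v)$ with probability $\frac34x_{uv}$.
Equation~\eqref{eq:increment}, with $\Psi(y)=y$ and $\Psi(y)=y^2$, shows that $\theta'_u$ meets the conditions on the mean and the variance.
Finally $\theta'_u\le Z_u\le C(a_u+x_{uv})$.
So the invariant is maintained.

\paragraph{Polynomial Time.}
We find the distributions $\mathcal D_v$ approximately, by Blackwell's approachability method~\cite{Blackwell}.
Assume $\eps<1$.
First replace the value $x$ of each edge by $(1-\eps)x+\xi$, where $\xi=\eps/n$.
The result is a fractional matching with all values at least $\xi$.
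Let $\zeta=10^{-6}\eps\xi^2$, and relax the invariant to
\begin{equation}\label{eq:relaxed}
0\le\theta\le C(a),\qquad|\E[\theta]-m(a)|\le\zeta,\qquad\E[\theta^2]\le m(a)^2+V(a)+\zeta.
\end{equation}

We claim that the same $p_u$ and $q_u$ still satisfy the hypotheses of Lemma~\ref{lem:simulation}.
This is clear for $a=0$.
For $a\ge\xi$, put
\[
\kappa=63\zeta/\xi,\qquad\tilde\theta=m(a)+(1-\kappa)(\theta-\E[\theta]).
\]
We have $\Var[\theta]\le V(a)+3\zeta$ and $\kappa V(a)\ge3\zeta$.
Also $\kappa m(a)\ge\zeta$ and $\kappa(C(a)-m(a))\ge\kappa a/4\ge\zeta$.
Hence $\tilde\theta$ satisfies~\eqref{eq:invariant}.
Since $|\tilde\theta-\theta|\le64\zeta/\xi$ and $x\ge\xi$, the total variation distance between $\theta+xX$ and $\tilde\theta+xX$ is at most $64\zeta/\xi^2<10^{-4}$.
So passing from $\tilde\theta$ to $\theta$ changes $\Pr[Y\ge Z]$, and $\E[(z-Y)^+]$ for $z\le1$, by less than $10^{-4}$.
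The margins in Lemmas~\ref{lem:available} and~\ref{lem:variance} absorb these changes, which proves the claim.

When $v$ arrives, set $w_u=\lambda_u=0$ for all neighbors and perform $T$ rounds.
In each round, form the profile~\eqref{eq:bid} with weights $w_u$ and $F_u=\lambda_uf_u$; its bids have closed forms.
Simulate the algorithm from the beginning with fresh ranks and fresh draws, using this profile at $v$.
Then update
\[
w_u\gets w_u+p_u-I_u,\qquad\lambda_u\gets(\lambda_u+2y_uI_u-q_u)^+.
\]
Let $\mathcal D_v$ be uniform over the $T$ profiles.
The simulations are independent of the actual run, so we may condition on the distributions that they produce.

Suppose that~\eqref{eq:relaxed} holds before $v$.
By~\eqref{eq:dual}, the quantity $\sum_u\big(w_u(p_u-I_u)+\lambda_u(2y_uI_u-q_u)\big)$ has non-positive conditional expectation in each round.
As $p_u,q_u\in[0,1]$, the final multipliers therefore satisfy $\E\sum_u(w_u^2+\lambda_u^2)\le5nT$.
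The sum of $p_u-I_u$ over the rounds equals the final $w_u$.
The sum of $2y_uI_u-q_u$ is at most the final $\lambda_u$.
Replacing the terms of either sum by their conditional expectations changes it by a martingale with second moment at most $4T$.
Thus $\mathcal D_v$ violates $\E[I_u]=p_u$ and $\E[2y_uI_u]\le q_u$ by amounts whose expectations are $O(\sqrt{n/T})$.

By Markov's inequality and a union bound, some $T=\mathrm{poly}(n,1/\eps)$ makes all violations at all arrivals at most $\zeta/n$, with probability at least $1-\eps$.
In that event~\eqref{eq:increment} shows that~\eqref{eq:relaxed} holds throughout.
An edge of original value $x$ is therefore matched with probability at least
\[
(1-\eps)\Big(\tfrac34\big((1-\eps)x+\xi\big)-\zeta\Big)\ge\tfrac34(1-\eps)^2x.
\]
Rescaling $\eps$ completes the proof of Theorem~\ref{thm:main}.

\section{\Ranking\ with Small Edge Values}

We now prove Theorem~\ref{thm:small}, using the same algorithm with a different invariant.
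We may assume $1.1\sqrt\eps<1$.
Let $N=\lceil1/\sqrt\eps\rceil$, and let $U$ be uniform on the grid $\{0,\eps,\dots,(N-1)\eps\}$.
Let $\eta=\E[U]$, so that $\eta<\sqrt\eps/2$.
The \emph{gap} of a vertex with load $a$ and marginal rank $\theta$ is
\[
G=\eta+(1-\eta)a-\theta.
\]
We maintain the invariant
\begin{equation}\label{eq:small-invariant}
G\ge0,\qquad\E[(k\eps-G)^+]\le\E[(k\eps-U)^+]\quad\text{for }k=1,\dots,N-1.
\end{equation}
Initially $G=\eta$, and the invariant holds by Jensen's inequality.

The invariant implies that
\begin{equation}\label{eq:convex}
\E[\Phi(G)]\le\E[\Phi(U)]\quad\text{for every convex non-increasing $\Phi$ on $[0,\infty)$.}
\end{equation}
To see this, interpolate $\Phi$ linearly between the grid points, and extend it by a constant beyond the last one.
The resulting function is at least $\Phi$ and agrees with $\Phi$ on the grid.
It is also a constant plus a non-negative combination of the functions $(k\eps-\cdot)^+$.

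The reason for choosing $U$ is that one exponential step does not make it worse.

\begin{lemma}[Stability]\label{lem:stable}
For $0<\gamma\le\eps$ and $1\le k\le N-1$,
\[
\E\big[\big(k\eps-(U+\gamma-\gamma X)^+\big)^+\big]\le\E[(k\eps-U)^+].
\]
\end{lemma}
\begin{proof}
Let $J(s)=\sum_{i=0}^{N-1}\min\{(i\eps+s)^+,k\eps\}$.
This function has slope $k$ on $(0,\eps)$ and slope at most $k$ everywhere.
Hence $J(s)\ge J(0)+ks$ for all $s\le\eps$.
The variable $\gamma-\gamma X$ is at most $\eps$ and has mean zero, so $\E[J(\gamma-\gamma X)]\ge J(0)$.
Dividing by $N$ and subtracting from $k\eps$ gives the claim.
\end{proof}

Consider a new edge of value $x\le\eps$ at a vertex satisfying~\eqref{eq:small-invariant}.
We use the parameters
\[
\gamma=(1-\eta)x,\qquad C=Z=\eta+(1-\eta)(a+x),\qquad p=(1-1.1\sqrt\eps)x.
\]
Then $Z-\theta=G+\gamma$, and the ideal rank $Y$ equals $\theta+\gamma X$ whenever either of them is below $Z$.

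\begin{lemma}\label{lem:small}
We have $p<\gamma\Pr[Y<Z]$.
Moreover, let $z$ satisfy $\gamma\Pr[Y<z]=p$, and let $\tau_k=Z-k\eps$.
Then for $1\le k\le N-1$,
\begin{equation}\label{eq:hinge}
\E[(\theta-\tau_k)^+]+\gamma\Pr[\tau_k\le Y<z]<\E[(k\eps-U)^+].
\end{equation}
\end{lemma}
\begin{proof}
By~\eqref{eq:convex},
\[
\gamma\Pr[Y<Z]=\gamma\E\big[1-e^{-1-G/\gamma}\big]\ge p^*:=\gamma\E\big[1-e^{-1-U/\gamma}\big].
\]
Since $\gamma\le\eps$, we have $\E[e^{-1-U/\gamma}]\le\frac1N\sum_{i\ge1}e^{-i}<0.59\sqrt\eps$.
Hence $p^*>(1-0.5\sqrt\eps)(1-0.59\sqrt\eps)x>p$, which proves the first claim.

For the second claim, note that $\theta-\tau_k=k\eps-\gamma-G$.
If $z\le\tau_k$, then by~\eqref{eq:convex} the left side of~\eqref{eq:hinge} is
\[
\E[(k\eps-\gamma-G)^+]\le\E[(k\eps-\gamma-U)^+]<\E[(k\eps-U)^+].
\]

Suppose now that $z>\tau_k$.
Let $\rho(s)=s$ for $s\ge0$ and $\rho(s)=\gamma(e^{s/\gamma}-1)$ for $s<0$.
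This function is convex and increasing, and
\[
\gamma\Pr[Y<\tau_k\mid\theta]=(\theta-\tau_k)^+-\rho(\theta-\tau_k).
\]
So the left side of~\eqref{eq:hinge} equals $p+\E[\rho(k\eps-\gamma-G)]$.
By~\eqref{eq:convex}, this is strictly less than $p^*+\E[\rho(k\eps-\gamma-U)]$.
For every $r\ge0$, direct integration gives
\[
\gamma(1-e^{-r/\gamma})+\rho(k\eps-r)=\E\big[\big(k\eps-(r-\gamma X)^+\big)^+\big].
\]
Taking $r=U+\gamma$ and applying Lemma~\ref{lem:stable} proves~\eqref{eq:hinge}.
\end{proof}

To complete the proof of Theorem~\ref{thm:small}, apply Lemma~\ref{lem:simulation} at each arrival.
For each neighbor, use the parameters above together with
\[
f_k(y)=\one[y\ge\tau_k],\qquad q_k=\E[(k\eps-U)^+]-\E[(\theta-\tau_k)^+].
\]
The hypotheses hold by Lemma~\ref{lem:small}.
The new gap is $G'=Z-\theta'\ge0$.
Equation~\eqref{eq:increment} with $\Psi(y)=(y-\tau_k)^+$ gives
\[
\E[(k\eps-G')^+]=\E[(\theta'-\tau_k)^+]\le\E[(\theta-\tau_k)^+]+q_k=\E[(k\eps-U)^+].
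\]
Thus the invariant is maintained, and every edge $(u,v)$ is matched with probability $(1-1.1\sqrt\eps)\,x_{uv}$.

\begin{thebibliography}{99}
\small

\bibitem{AGKM}
G.~Aggarwal, G.~Goel, C.~Karande, and A.~Mehta.
Online vertex-weighted bipartite matching and single-bid budgeted allocations.
In \emph{SODA}, 2011.

\bibitem{Blackwell}
D.~Blackwell.
An analog of the minimax theorem for vector payoffs.
\emph{Pacific Journal of Mathematics}, 6(1):1--8, 1956.

\bibitem{BSVW}
J.~Blikstad, O.~Svensson, R.~Vintan, and D.~Wajc.
Online edge coloring is (nearly) as easy as offline.
In \emph{STOC}, 2024.

\bibitem{BDPSW}
M.~Braverman, M.~Derakhshan, T.~Pollner, A.~Saberi, and D.~Wajc.
New philosopher inequalities for online Bayesian matching, via pivotal sampling.
In \emph{SODA}, 2025.

\bibitem{BNW}
N.~Buchbinder, J.~Naor, and D.~Wajc.
Lossless online rounding for online bipartite matching (despite its impossibility).
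In \emph{SODA}, 2023.

\bibitem{CPW}
I.~R. Cohen, B.~Peng, and D.~Wajc.
Tight bounds for online edge coloring.
In \emph{FOCS}, 2019.

\bibitem{CW}
I.~R. Cohen and D.~Wajc.
Randomized online matching in regular graphs.
In \emph{SODA}, 2018.

\bibitem{CGK}
P.~Cramton, R.~Gibbons, and P.~Klemperer.
Dissolving a partnership efficiently.
\emph{Econometrica}, 55(3):615--632, 1987.

\bibitem{DJK}
N.~R. Devanur, K.~Jain, and R.~D. Kleinberg.
Randomized primal-dual analysis of RANKING for online bipartite matching.
In \emph{SODA}, 2013.

\bibitem{FHTZ}
M.~Fahrbach, Z.~Huang, R.~Tao, and M.~Zadimoghaddam.
Edge-weighted online bipartite matching.
In \emph{FOCS}, 2020.

\bibitem{GHHNYZ}
R.~Gao, Z.~He, Z.~Huang, Z.~Nie, B.~Yuan, and Y.~Zhong.
Improved online correlated selection.
In \emph{FOCS}, 2021.

\bibitem{HLRV}
D.~G. Harris, G.~Z. Li, N.~Raju, and R.~Valieva.
The Dirichlet mechanism for rounding with strong negative correlation, with applications.
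Preprint, 2026. Cited from memory, for comparison only.

\bibitem{KVV}
R.~M. Karp, U.~V. Vazirani, and V.~V. Vazirani.
An optimal algorithm for on-line bipartite matching.
In \emph{STOC}, 1990.

\bibitem{NSW}
J.~Naor, A.~Srinivasan, and D.~Wajc.
Online dependent rounding schemes for bipartite matchings, with applications.
In \emph{SODA}, 2025.

\bibitem{TWZ}
Z.~G. Tang, X.~Wu, and Y.~Zhang.
A simple $1-1/e$ approximation for oblivious bipartite matching.
arXiv preprint, February 2020.

\end{thebibliography}

\end{document}
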